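\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\est}{\widehat{\mathrm{dist}}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}

\title{Fault-Tolerant Distance Labels with No Dependence\\ on the Number of Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fault-tolerant distance labeling gives a short string to every vertex and edge of a graph, so that the distance from $s$ to $t$ after a set $F$ of edges fails can be estimated from the labels of $s$, $t$ and $F$ alone. Known schemes pay for the number $f$ of faults. Dory and Parter (PODC 2021) obtain $\Ot(n^{1/k})$-bit labels with stretch $O(kf)$, while Haeupler, Long, Roeyskoe and Saranurak (2026) obtain stretch $O(k^4)$ with $\Ot(f^4n^{1/k})$ bits. Must the stretch or the label size grow with $f$?

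We show that neither has to. For every $k\ge1$, we construct in deterministic polynomial time labels of $\Ot(n^{1/k})$ bits that give stretch $O(k^4)$ for \emph{every} set of failed edges, however large. When the failures are chosen obliviously, we improve the stretch to $O(k^2)$ at the same label size. In particular, polylogarithmic labels give polylogarithmic stretch under any number of edge faults.

The deterministic scheme builds on a principle that Khanna, Konrad and Putterman recently used to compress distance oracles: after deletions, most of a well-connected piece is still close together for structural reasons, and only the badly damaged remainder has to be recovered from a code. We arrange that the failures which damage a region also supply enough code symbols to recover it.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A labeling scheme is a data structure that is split among the vertices and edges of a graph, and in which a query sees only the pieces belonging to its own arguments. Distance labels, formalized by Peleg \cite{Pel00}, are well understood when nothing fails. Thorup and Zwick \cite{TZ05} achieve stretch $2k-1$ with $\Ot(n^{1/k})$ bits, and graphs of high girth show that stretch $\alpha$ requires $n^{\Omega(1/\alpha)}$ bits. Courcelle and Twigg \cite{CT07} began the study of labels that remain useful after failures.

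\begin{definition}\label{def:labels}
An \textbf{$f$-fault-tolerant distance labeling with stretch $\alpha$} assigns a label to each vertex and each edge of a graph $G=(V,E)$. For $s,t\in V$ and $F\subseteq E$ with $|F|\le f$, a decoder receives only the labels of $s$, $t$ and the edges of $F$, and returns a value with
\[
\dist_{G-F}(s,t)\le\est_{G-F}(s,t)\le\alpha\cdot\dist_{G-F}(s,t).
\]
The \emph{size} of the labeling is the length of its longest label.
\end{definition}

For the easier task of deciding whether $s$ and $t$ are still \emph{connected}, the number of faults turns out not to matter. Dory and Parter \cite{DP21} gave randomized labels of $O(\log^3n)$ bits for every $f$. Deterministic polynomial-time constructions went from $\Ot(f^2)$ bits \cite{IEWM23} to $\Ot(\sqrt f)$ bits \cite{LPS25}, and very recently to $O(\log^2n)$ bits \cite{LPS26}.

Distances have been harder. The reduction to connectivity in \cite{DP21} gives labels of $\Ot(n^{1/k})$ bits, but its stretch is $(8k-2)(f+1)$. Haeupler, Long, Roeyskoe and Saranurak \cite{HLRS26} gave the first scheme for general graphs with constant stretch under many faults. It has stretch $O(k^4)$ and size $\Ot(f^4n^{1/k})$. Here the cost has moved from the stretch to the size, and at $f=n^{1/2}$ the bound is already larger than a description of the whole graph. For \emph{vertex} faults such a cost cannot be avoided, since even connectivity needs $\Omega(f)$ bits \cite{PPP24}. No such obstruction is known for edge faults, which brings us to the question studied here:

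\begin{center}
\emph{Is there a distance labeling under edge faults whose stretch and size are both independent of $f$?}
\end{center}

We prove that there is, and that it can be made deterministic.

\paragraph{Our conceptual approach.}
Khanna, Konrad and Putterman \cite{KKP26} showed that a centralized $f$-fault-tolerant distance oracle can be much smaller than any fault-tolerant spanner. They do not store the edges of a high-degree expander. Vertices that keep a large degree after the deletions are provably close to each other, the remaining vertices have their edges recovered from Reed--Solomon sketches, and counters updated by subtraction tell the two kinds apart. We use the same three ingredients: a core that certifies itself, exact recovery of what falls out of the core, and counters. Their sketches are sized for a fixed $f$ and are all available to the query algorithm, and a labeling can afford neither property. We instead spread the code symbols over the edges, so that the amount of information reaching the decoder grows with the damage.

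\subsection{Our Contributions}

Throughout, graphs are simple and undirected, with positive integer edge lengths bounded by $\mathrm{poly}(n)$. The notation $\Ot$ hides a fixed power of $\log n$ that does not depend on $k$.

\paragraph{Deterministic Labels}
Our main result is a single labeling that handles all $2^{|E|}$ failure sets.

\begin{theorem}[Deterministic labels for any number of faults]\label{thm:det}
There is a \emph{deterministic} polynomial-time algorithm which, given $G=(V,E)$ and an integer $k\ge1$, computes labels that:
\begin{enumerate}
\item have $\Ot(n^{1/k})$ bits each, and
\item for every $F\subseteq E$ and all $s,t\in V$, determine a value with
\[
\dist_{G-F}(s,t)\le\est_{G-F}(s,t)\le O(k^4)\cdot\dist_{G-F}(s,t).
\]
\end{enumerate}
The decoder runs in time polynomial in the total length of the labels it receives.
\end{theorem}

This keeps the stretch of \cite{HLRS26} and removes the factor $f^4$ from the size. Taking $k=\lceil\log n\rceil$ gives labels of $\mathrm{polylog}(n)$ bits with stretch $O(\log^4n)$. To our knowledge, this combination was previously available only for polylogarithmic $f$, even with randomization.

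\paragraph{Labels Against an Oblivious Adversary}
If each query only has to succeed with high probability, as in \cite{DP21}, we improve the stretch as well.

\begin{theorem}[Randomized labels with stretch $O(k^2)$]\label{thm:rand}
There is a \emph{randomized} polynomial-time algorithm which, given $G=(V,E)$ and an integer $k\ge1$, computes labels that:
\begin{enumerate}
\item have $\Ot(n^{1/k})$ bits each, and
\item for every $F\subseteq E$ and all $s,t\in V$, determine a value $\est_{G-F}(s,t)\ge\dist_{G-F}(s,t)$.
\end{enumerate}
For each fixed query $(s,t,F)$, this value is $O(k^2)\cdot\dist_{G-F}(s,t)$ with probability at least $1-n^{-100}$.
\end{theorem}

In both theorems, constant stretch is achieved with $n^{\varepsilon}$ bits for any fixed $\varepsilon>0$, and polynomial size is necessary for constant stretch even when $F=\emptyset$. We do not reach the stretch $O(k)$ that is possible without faults.

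\paragraph{Comparison with Prior Works}
The closest earlier result is \cite{HLRS26}, which brought length-constrained expander hierarchies to this problem. Our hierarchy is a variant of that object, and we construct it from scratch. Long \cite{Lon26} gives constant-stretch labels for vertex faults, where a dependence on $f$ is necessary. The paper \cite{KKP26} studies centralized oracles and streams, and does not consider labels.

Several of our tools have earlier sources. Placing Reed--Solomon shares on edges is due to Long, Pettie and Saranurak \cite{LPS25}. The random walk in Section~\ref{sec:router} is the coordinate-fixing scheme of Valiant and Brebner \cite{VB81}. Section~\ref{sec:hierarchy} uses the exponential potential of Haeupler, R\"acke and Ghaffari \cite{HRG22} and the online routing rule of Awerbuch, Azar and Plotkin \cite{AAP93}. Lemma~\ref{lem:basic} refines the decomposition of replacement paths into shortest paths \cite{ABKCM02}, and detours through the endpoints of failed edges appear in \cite{CCFK17}. Section~\ref{sec:oblivious} adapts R\"acke's multiplicative-weights argument \cite{Rac08}, mixing lengths with congestion weights as in \cite{GHZ21}.

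\subsection{Technical Overview}

\subsubsection{A Core That Pays for Its Own Recovery}

Write $\kappa\approx n^{1/k}$. Suppose that we can identify a set $M$ of edges with the points of a grid $[\kappa]^r$, and embed the grid's links into $G$ as short walks with low congestion. From any point, resampling the coordinates one at a time leads to a uniformly random point. If this process usually avoids $F$ from two different starting points, then those two points are close in $G-F$.

The process is often blocked only if, for some $i$, many of the links leaving the subcube reached after $i-1$ steps are broken. We therefore encode a description of that subcube and give a few code symbols to each of those links. Each edge of $G$ stores the symbols of the links that pass through it. When many of the links break, the failed edges deliver enough symbols to decode the subcube. Thus every edge of $M$ is either \emph{exposed}, meaning that the decoder learns its description, or belongs to a core of small diameter. No bound on $|F|$ enters this argument.

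\subsubsection{Chaining Cores with Counters}

A general graph has bottlenecks that prevent such embeddings. We move the bottlenecks up to a higher level, obtaining nested edge sets $A_0\supseteq A_1\supseteq\cdots$ that shrink by a factor $\kappa$ each time. At level $j$, edges of $A_j$ that are close to one another, without crossing $A_{j+1}$, share a grid.

Consider a short surviving path with no exposed edge. Its first edge in $A_j$ lies in a core of level $j-1$ and also in a core of level $j$, so the path witnesses a chain of overlapping cores. The decoder never sees these witnesses. However, it knows how many edges two grids have in common, and it can subtract the exposed ones. A positive remainder proves that the two cores meet.

\subsubsection{Handling All Failure Sets at Once}

A failed embedding only identifies a \emph{fractional} set of bottlenecks. Rounding it means hitting every relevant path, and $f$ faults can produce $n^{\Theta(f)}$ different shortest paths. A direct rounding would therefore bring back a factor of $f$. We avoid this by showing that, at the cost of a factor $3$ in length, a shortest path in $G-F$ can be rerouted through endpoints of failed edges so that each piece comes from one fixed family of $O(n^5)$ walks. Only this family has to be hit.

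\subsubsection{Oblivious Failures}

An oblivious adversary cannot aim at a few randomly chosen routes. We can therefore replace the cores by sampled routes whose survival the decoder checks directly. Each edge also stores a small sample of other edges, chosen so that whenever $F$ is likely to block the route standing in for a path, some edge of that path is exposed. This saves two factors of $k$.

\subsection{Open Questions}
\begin{enumerate}
\item \textbf{Optimal Stretch.} Can labels of $\Ot(n^{1/k})$ bits achieve stretch $O(k)$ under any number of edge faults? In Theorem~\ref{thm:rand}, one factor of $k$ is the radius of a cluster and the other is the number of levels.
\item \textbf{The Cost of Determinism.} Can a deterministic scheme match the stretch $O(k^2)$?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}

The graph $G=(V,E)$ has $n\ge2$ vertices, $m\ge1$ edges and lengths $\ell(e)$. The length $\ell(P)$ of a walk counts edges with multiplicity. For any other function $w$ on the edges, $w(P)$ is the sum over the distinct edges of $P$. A walk \emph{avoids} an edge set if it uses none of its edges. We write $V(F)$ for the set of endpoints of $F$.

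In Sections~2--6 we fix an integer $1\le k\le\lceil\log_2n\rceil$ and put
\[
\kappa=\lceil n^{1/k}\rceil,\qquad d=2k.
\]
Then $2\le\kappa\le n$, $\kappa^k\ge n$ and $2m<\kappa^d$. We prove size bounds of the form $\Ot(\kappa^{O(1)})$ and rescale $k$ at the end. A \emph{scale} is a power of two between $1$ and $8n\max_e\ell(e)$, so there are $O(\log n)$ scales.

\subsection{Covers, Codes and Hitting Sets}

\begin{fact}[Sparse covers \cite{AP90}]\label{fact:cover}
Given an $n$-vertex graph with positive lengths and a radius $\lambda$, one can compute in deterministic polynomial time a family of vertex sets, called \emph{clusters}, such that:
\begin{enumerate}
\item every ball of radius $\lambda$ is contained in some cluster;
\item every cluster has a rooted spanning tree of depth at most $2k\lambda$;
\item every vertex lies in at most $\omega=O(k\kappa)$ clusters.
\end{enumerate}
\end{fact}

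\begin{fact}[Reed--Solomon codes]\label{fact:rs}
Let $q\le q'\le\mathrm{poly}(n)$ and $R\ge\log n$. Any $q$ strings of $R$ bits can be encoded as $q'$ symbols of $O(R)$ bits, so that any $q$ symbols together with their indices determine the strings. Encoding and decoding take polynomial time.
\end{fact}

This is polynomial interpolation, applied word by word over a field of size $\mathrm{poly}(n)$.

\begin{fact}[Greedy hitting sets \cite{Lov75}]\label{fact:hit}
Let $w:E\to\mathbb{R}_{\ge0}$, and consider $N\ge1$ edge sets, each of $w$-weight at least $1$. The greedy algorithm finds at most $(1+\ln N)\|w\|_1$ edges that meet all of these sets.
\end{fact}

\subsection{Basic Walks}

Number the edges $e_1,\dots,e_m$ and put $\ell'(e_i)=\ell(e_i)+2^{-i}$. Distinct simple paths between two vertices have distinct $\ell'$-lengths, and an $\ell'$-shortest path is also $\ell$-shortest. The \emph{canonical path} $P(u,v)$ is the $\ell'$-shortest path from $u$ to $v$ in $G$. Subpaths and reversals of canonical paths are canonical.

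\begin{definition}
A \emph{basic walk} is a concatenation of at most four pieces, each of which is a canonical path (possibly a single vertex) or a single edge. The set of basic walks is denoted by $\cW$.
\end{definition}

The set $\cW$ is closed under taking subwalks and reversals, and $|\cW|\le n(2n)^4$.

\begin{lemma}\label{lem:basic}
Suppose that $s$ and $t$ are connected in $G-F$. Then $G-F$ contains a walk from $s$ to $t$ of length at most $3\cdot\dist_{G-F}(s,t)$ that is a concatenation of basic walks, each with both ends in $\{s,t\}\cup V(F)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the $\ell'$-shortest path from $s$ to $t$ in $G-F$, and put $b_0=s$. If $\pi[b_i,t]$ is canonical, stop and put $q=i$. Otherwise let $b_{i+1}$ be the first vertex after $b_i$ for which $\pi[b_i,b_{i+1}]$ is not canonical. Then $\pi[b_i,b_{i+1}]$ is a canonical path followed by one edge.

Let $i<q$. The path $\pi[b_i,b_{i+1}]$ is $\ell'$-shortest in $G-F$ and differs from $P(b_i,b_{i+1})$, so the latter contains an edge of $F$. Let $Q_i$ be the part of $P(b_i,b_{i+1})$ before its first failed edge, and let $z_i\in V(F)$ be the last vertex of $Q_i$. The path $Q_i$ is canonical, avoids $F$, and has $\ell(Q_i)\le\ell(\pi[b_i,b_{i+1}])$.

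Now follow $\pi$, and at each $b_i$ with $i<q$ walk along $Q_i$ to $z_i$ and back. The total length is at most $3\ell(\pi)$. If $q=0$, this walk is canonical. Otherwise, cut it at these visits to $z_0,\dots,z_{q-1}$. The first part is $Q_0$. Each later part consists of the reversal of some $Q_i$, a canonical path, one edge, and finally either $Q_{i+1}$ or $\pi[b_q,t]$. All parts are basic.
\end{proof}

\section{Robustness of Routers Under Arbitrary Edge Deletions}\label{sec:router}

We begin with the structure that supplies our cores.

\begin{definition}\label{def:router}
Let $\emptyset\ne M\subseteq E$ and $r=\max\{1,\lceil\log_\kappa|M|\rceil\}$, so that $r\le2k$. The \emph{router} on $M$ has \emph{slots} $[\kappa]^r$. Each slot has an \emph{owner} in $M$, chosen so that every edge of $M$ owns at least $1$ and at most $\kappa$ slots. For each slot $a$, each $i\in[r]$ and each $b\in[\kappa]$, there is a \emph{link} $(a,i,b)$ from $a$ to the slot obtained by setting the $i$th coordinate of $a$ to $b$.

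An \emph{embedding of length $\Lambda$} assigns to each link a walk in $G$ of length at most $\Lambda$ that contains the owners of both ends of the link.
\end{definition}

A slot is the tail of $r\kappa$ links and the head of $r\kappa$ links. So each edge of $M$ owns at most $4k\kappa^2$ link ends. A link is \emph{broken} by $F$ if its walk contains an edge of $F$.

\begin{lemma}[Robustness of routers]\label{lem:robust}
Suppose that the router on $M$ has an embedding of length $\Lambda$, and that every edge of $M$ has a \emph{record} of $R\ge\log n$ bits. Then one can give each link a \emph{share} of $O(kR)$ bits such that, for every $F\subseteq E$, there is a set $X_M\subseteq M$ with the following properties:
\begin{enumerate}
\item The records of the edges in $X_M$ can be computed from the shares of the broken links.
\item If $e,e'\in M\setminus X_M$, then every endpoint of $e$ is within distance $4k\Lambda$ of every endpoint of $e'$ in $G-F$.
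\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in[r]$, an \emph{$i$-block} is a maximal set of slots that agree in coordinates $i,\dots,r$. It has $\kappa^{i-1}$ slots. The \emph{links of} an $i$-block $B$ are the $\kappa^i$ links $(a,i,b)$ with $a\in B$. Every link belongs to exactly one block.

For each $i$-block $B$, apply Fact~\ref{fact:rs} to the records of the owners of its $\kappa^{i-1}$ slots, producing $3r\kappa^i$ symbols. Give $3r$ of these symbols to each link of $B$. The share of a link consists of its symbols, its name and the value $r$.

Call $B$ \emph{damaged} if at least $\kappa^i/(3r)$ of its links are broken. Let $X_M$ be the set of owners of slots in damaged blocks. The broken links of a damaged block carry at least $\kappa^i$ distinct symbols, which is enough to decode it. This proves the first property.

For the second, let $a$ be a slot owned by $e\notin X_M$. No block containing $a$ is damaged. Starting from $a$, for $i=1,\dots,r$ in turn, replace coordinate $i$ by an independent uniform value and follow the corresponding link. Just before step $i$, the current slot is uniform in the $i$-block of $a$. Step $i$ therefore uses a uniform link of that block, and this link is broken with probability less than $1/(3r)$. So with probability more than $2/3$, none of the $r$ links is broken. The final slot is uniform in $[\kappa]^r$. It follows that more than two thirds of all slots can be reached from $a$ by $r$ unbroken links.

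The same holds for a slot owned by $e'$, so some slot is reached from both. The walks of the $2r$ links involved avoid $F$, and consecutive walks share the owner of their common slot. Their union is thus a connected subgraph of $G-F$ that contains $e$ and $e'$ and has total length at most $2r\Lambda\le4k\Lambda$.
\end{proof}

\section{Embedding a Hierarchy of Routers}\label{sec:hierarchy}

We now show how to find routers in an arbitrary graph. Fix a scale $h$, and call a basic walk \emph{short} if its length is at most $h$.

\begin{lemma}\label{lem:hierarchy}
One can compute in deterministic polynomial time edge sets
\[
\{e:\ell(e)\le h\}=A_0\supseteq A_1\supseteq\dots\supseteq A_d=\emptyset
\]
and families of clusters $\cK_0,\dots,\cK_{d-1}$ with the following properties. For $K\in\cK_j$, let $M(K)$ be the set of edges of $A_j$ with an endpoint in $K$, called the \emph{members} of $K$.
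\begin{enumerate}
\item Every vertex lies in at most $\omega$ clusters of each $\cK_j$.
\item For every vertex $x$ and every $j<d$, some cluster $K_j(x)\in\cK_j$ contains all vertices reachable from $x$ by a short basic walk that avoids $A_{j+1}$.
\item The router on each nonempty $M(K)$ has an embedding of length $66k^2h$.
\item Every edge of $G$ lies on the walks of $\Ot(\kappa^6)$ links in total.
\end{enumerate}
\end{lemma}

\subsection{Constructing the Hierarchy}

Given the current set $A_{j+1}$, let $\Gamma_j$ be the unweighted graph on $V$ in which two vertices are adjacent if a short basic walk between them avoids $A_{j+1}$. We take $\cK_j$ to be a sparse cover of $\Gamma_j$ with radius $1$. Its clusters have diameter at most $\rho=4k$ in $\Gamma_j$.

For each member of a cluster $K$, fix one of its endpoints in $K$ as its \emph{anchor}. The anchors of a link are the anchors of the owners of its two ends. To embed a link, we find a path between its anchors and attach the two owners to it.

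An edge is a member of at most $2\omega$ clusters of $\cK_j$, so at level $j$ it owns at most $\Delta=8k\kappa^2\omega$ link ends. We use the parameters
\[
L=8k\rho=32k^2,\qquad \beta=\lceil1+\ln|\cW|\rceil,\qquad
\frac1\eta=24\,L\,d\,\beta\,\kappa^3\Delta\lceil\ln n\rceil=\Ot(\kappa^6).
\]
Algorithm~\ref{alg:hierarchy} tries to route all links while penalizing edges that are used often. If too many links cannot be routed, it promotes a few edges to the next level and starts over.

\begin{algorithm}[ht]
\caption{BuildHierarchy$(G,h)$}\label{alg:hierarchy}
$A_0=\{e:\ell(e)\le h\}$ and $A_1=\dots=A_d=\emptyset$.\\
\For{$j=0,\dots,d-1$\label{line:start}}{
Compute $\cK_j$, and let $\cD$ be the set of links of all its routers.\\
\While{$\cD\ne\emptyset$}{
Set $w(e)=\eta/m$ for every $e\in E$.\\
\For{each link in $\cD$}{
Find a cheapest path $Q$ between its anchors under the costs $\ell/h+w$.\\
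If $Q$ costs at most $2L$, \emph{accept} $Q$ and multiply $w$ by $1+\eta$ on its edges. Otherwise \emph{reject} the link.
}
\eIf{at most half of $\cD$ was rejected}{
Replace $\cD$ by the set of rejected links.
}{
Use Fact~\ref{fact:hit} to find $C\subseteq A_0$ meeting every short basic walk $P$ with $w(P)\ge1$.\\
Add $C$ to each of $A_1,\dots,A_{j+1}$. \tcp{A promotion at level $j$.}
Discard all covers and paths, and restart at line~\ref{line:start}.
}
}
}
\Return{the sets $A_j$, the covers $\cK_j$ and the accepted paths.}
\end{algorithm}

We call one iteration of the while loop a \emph{round}.

\begin{claim}\label{clm:round}
At the end of a round that started with the set $\cD$:
\begin{enumerate}
\item $\|w\|_1\le3L\eta|\cD|$;
\item every edge lies on $O(\eta^{-1}\log n)$ paths accepted in the round;
\item if the round ends in a promotion at level $j$, then the anchors of every rejected link are at distance more than $L$ in the new graph $\Gamma_j$.
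\end{enumerate}
\end{claim}

\begin{proof}
Initially $\|w\|_1=\eta$, and an accepted path $Q$ adds $\eta\,w(Q)\le2L\eta$. This gives the first item. If an edge lies on $p$ accepted paths, then its weight when the last one was chosen was $(1+\eta)^{p-1}\eta/m\le2L$. This gives the second.

After a promotion, every edge of $\Gamma_j$ comes from a short basic walk $P$ that avoids $C$, so $w(P)<1$. Its ends are therefore joined in $G$ by a path of cost less than $2$. Vertices at distance at most $L$ in the new $\Gamma_j$ are thus joined by a path of cost at most $2L$ under the final weights. Weights only increase during a round, so a link with such anchors would have been accepted.
\end{proof}

\subsection{Bounding the Number of Promoted Edges}

We charge promotions to the potentials
\[
Z_j(u)=\sum_{z\in V}\kappa^{-\dist_{\Gamma_j}(u,z)/\rho}\in[1,n],
\]
where $\kappa^{-\infty}=0$. The sets $A_j$ only grow, so the graphs $\Gamma_j$ only lose edges and no $Z_j(u)$ ever increases.

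\begin{claim}\label{clm:drop}
Consider a promotion at level $j$, and let $\delta(u)\ge0$ be the resulting decrease in $\ln Z_j(u)$. If $u,v$ are the anchors of a rejected link, then $\delta(u)+\delta(v)\ge1/(2\kappa^2)$.
\end{claim}

\begin{proof}
Let $\mu$ and $\mu'$ be the distances in $\Gamma_j$ before and after the promotion, and let $Z$ be the potential before it. Put
\[
a_z=\frac{\kappa^{-\mu(u,z)/\rho}}{Z(u)},\qquad
a'_z=\frac{\kappa^{-\mu'(u,z)/\rho}}{Z(u)},
\]
and define $b_z,b'_z$ in the same way for $v$. Then $a'_z\le a_z$, $b'_z\le b_z$ and $\sum_za_z=1$. The vertices $u,v$ shared a cluster, so $\mu(u,v)\le\rho$. Corresponding terms of $Z(u)$ and $Z(v)$ thus differ by a factor of at most $\kappa$, which gives $b_z\ge a_z/\kappa^2$.

By Claim~\ref{clm:round}, $\mu'(u,v)>L$. So every $z$ is at $\mu'$-distance more than $L/2=4k\rho$ from $u$ or from $v$, and $\min\{a'_z,b'_z\}\le\kappa^{-4k}\le n^{-4}$. Therefore
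\[
(a_z-a'_z)+(b_z-b'_z)\ge\min\{a_z,b_z\}-n^{-4}\ge a_z/\kappa^2-n^{-4}.
\]
Summing over $z$, we obtain
\[
\delta(u)+\delta(v)\ge(1-e^{-\delta(u)})+(1-e^{-\delta(v)})\ge\kappa^{-2}-n^{-3}\ge\frac1{2\kappa^2}.\qedhere
\]
\end{proof}

\begin{claim}\label{clm:shrink}
Algorithm~\ref{alg:hierarchy} runs in polynomial time, and its output satisfies $|A_{j+1}|\le|A_j|/\kappa$ for all $j<d$.
\end{claim}

\begin{proof}
A promotion at level $j$ increases a distance in $\Gamma_j$ from at most $\rho$ to more than $L$. It must therefore enlarge $A_{j+1}$, and so there are at most $dm$ promotions. Between promotions, each level has $O(\log n)$ rounds, since $\cD$ starts with at most $\Delta m$ links and halves in every round. Each round takes polynomial time because $|\cW|$ and $1/\eta$ are polynomial.

Consider one promotion at level $j$, and let $S=\sum_{e\in A_j}\sum_{u\in e}\delta(u)$, where $A_j$ is the set just before the promotion. More than $|\cD|/2$ links were rejected, and each edge of $A_j$ owns at most $\Delta$ link ends. Claim~\ref{clm:drop} therefore gives $|\cD|/(4\kappa^2)\le\Delta S$. By Fact~\ref{fact:hit} and Claim~\ref{clm:round},
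\[
|C|\le3L\eta\beta|\cD|\le12L\eta\beta\kappa^2\Delta\cdot S.
\]
From now on let $A_j$ denote the final set, which contains all earlier versions. Over the entire execution, each $\ln Z_j(u)$ decreases by at most $\ln n$. The values $S$ of all promotions at level $j$ thus sum to at most $2|A_j|\ln n$. By the choice of $\eta$, these promotions involve at most $|A_j|/(d\kappa)$ edges in total.

The set $A_{j+1}$ receives edges only from promotions at levels $i\ge j$, and the sets are nested. Hence
\[
|A_{j+1}|\le\sum_{i=j}^{d-1}\frac{|A_i|}{d\kappa}\le\frac{|A_j|}{\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
By Claim~\ref{clm:shrink}, $|A_d|\le m/\kappa^d<1$, so $A_d=\emptyset$. No promotion occurs in the last pass over the levels, so the covers are computed from the final graphs $\Gamma_j$. Properties 1 and 2 then follow from Fact~\ref{fact:cover}.

In that pass every link receives a path of length at most $2Lh$. Attaching the two owners adds at most $2h$, and $2L+2\le66k^2$. This is property 3. At each level, an edge lies on $O(\eta^{-1}\log n)$ accepted paths in each of $O(\log n)$ rounds, and is attached as an owner at most $\Delta$ times. Summing over the $d$ levels gives property 4.
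\end{proof}

\section{Deterministic Distance Labels in $\Ot(n^{1/k})$ Space}

We now combine Lemmas~\ref{lem:basic}, \ref{lem:robust} and \ref{lem:hierarchy} to prove Theorem~\ref{thm:det}.

\subsection{Constructing the Labels}

Apply Lemma~\ref{lem:hierarchy} at every scale. Clusters from different scales or levels are treated as different objects, and each cluster gets an $O(\log n)$-bit name. Write $h(K)$ for the scale of $K$, and $\cK(v)$ for the set of all clusters that contain $v$.

The \emph{record of a vertex} $v$ consists of:
\begin{enumerate}
\item the name of $v$, and the names and scales of the clusters in $\cK(v)$;
\item for each $K\in\cK(v)$, the number of members of $K$ incident to $v$;
\item for each pair $K,K'\in\cK(v)$, the number $|M(K)\cap M(K')|$.
\end{enumerate}
The \emph{record of an edge} consists of its length, the records of its two endpoints, and the list of clusters of which it is a member. Pad all edge records to the same length, and compute the shares of Lemma~\ref{lem:robust} for every router.

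The label of a vertex is its record. The label of an edge $g$ contains its record and, for every link whose walk contains $g$, the share of that link and the name of its cluster. Records contain no shares, so the definition is not circular.

\subsection{Bounding the Space}

\begin{lemma}\label{lem:space}
Every label has $\Ot(\kappa^8)$ bits.
\end{lemma}

\begin{proof}
There are $O(\log n)$ scales and $d=O(\log n)$ levels, so $|\cK(v)|=\Ot(\kappa)$. Each record, and hence each share, has $\Ot(\kappa^2)$ bits. By Lemma~\ref{lem:hierarchy}, an edge stores $\Ot(\kappa^6)$ shares.
\end{proof}

\subsection{Reporting Distances}

Fix a query $(s,t,F)$, and put $D=264k^3$. The set of \emph{exposed} edges is
\[
X=F\cup\bigcup_KX_{M(K)},
\]
where $K$ ranges over the clusters that have members. The labels of $F$ contain the shares of all broken links, so the decoder can compute the record of every edge in $X$. It therefore has the record of every vertex in $U=\{s,t\}\cup V(X)$.

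Call $M(K)\setminus X$ the \emph{core} of $K$. By Lemmas~\ref{lem:robust} and \ref{lem:hierarchy},
\begin{equation}\label{eq:core}
\dist_{G-F}(u,v)\le D\cdot h(K)\quad\text{whenever $u$ and $v$ are endpoints of edges in the core of $K$.}
\end{equation}
Algorithm~\ref{alg:report} represents each core by a single node.

\begin{algorithm}[ht]
\caption{ReportDistance$(s,t,F)$}\label{alg:report}
Decode the records of $X$.\\
Let $H$ have one node for each $v\in U$ and one for each cluster in $\bigcup_{v\in U}\cK(v)$.\\
Add every edge of $X\setminus F$ to $H$, with its own length.\\
\For{$v\in U$}{
For each $K\in\cK(v)$ whose core has an edge incident to $v$, join $v$ to $K$ with length $D\cdot h(K)$.\label{line:vertex}\\
For each pair $K,K'\in\cK(v)$ whose cores share an edge, join $K$ to $K'$ with length $D\cdot(h(K)+h(K'))$.\label{line:pair}
}
\Return{$\dist_H(s,t)$.}
\end{algorithm}

The tests in lines~\ref{line:vertex} and \ref{line:pair} can be carried out exactly. The record of $v$ gives the number of members of the required kind. The records of $X$ show how many of these are exposed, and the test succeeds precisely when the difference is positive.

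\begin{claim}\label{clm:sound}
$\dist_{G-F}(s,t)\le\dist_H(s,t)$.
\end{claim}

\begin{proof}
Map each cluster with a nonempty core to an endpoint of one of its core edges, and map each vertex of $U$ to itself. Clusters with empty cores are isolated in $H$. For every edge of $H$, the images of its ends are at distance at most its length in $G-F$. This is clear for edges of $X\setminus F$. For line~\ref{line:vertex} it is \eqref{eq:core}. For line~\ref{line:pair}, apply \eqref{eq:core} twice, passing through an endpoint of the shared edge.
\end{proof}

\begin{claim}\label{clm:chain}
If $P$ is a basic walk between $x,y\in U$ that avoids $X$, then $\dist_H(x,y)\le8dD\cdot\ell(P)$.
\end{claim}

\begin{proof}
We may assume that $P$ has an edge. Work at the scale $h$ with $h/2<\ell(P)\le h$. Then all subwalks of $P$ are short and all its edges are in $A_0$. Let $p<d$ be the largest index for which $P$ has an edge in $A_p$. For $0\le j\le p$, let $g_j$ be the first edge of $P$ in $A_j$, and let $u_j$ be the vertex from which $P$ first enters $g_j$.

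The part of $P$ before $g_j$ is a short basic walk from $x$ to $u_j$. It avoids $A_j$, and so it also avoids $A_{j+1}$. Property 2 of Lemma~\ref{lem:hierarchy} gives $u_j\in K_j(x)$, and also $u_j\in K_{j-1}(x)$ if $j\ge1$. Since $g_j\in A_j\setminus X$, the edge $g_j$ lies in the core of $K_j(x)$, and for $j\ge1$ also in the core of $K_{j-1}(x)$. Moreover, $g_0$ is incident to $x$, and all these clusters contain $x$. So $H$ contains the path
\[
x,\ K_0(x),\ K_1(x),\ \dots,\ K_p(x).
\]
The same argument for the reversal of $P$ gives the path $y,K_0(y),\dots,K_p(y)$.

Finally, $P$ avoids $A_{p+1}$, so every vertex of $P$ lies in both $K_p(x)$ and $K_p(y)$. Both clusters therefore belong to $\cK(x)$, and both cores contain $g_p$. The two clusters are thus equal or adjacent in $H$. Altogether,
\[
\dist_H(x,y)\le2Dh+(2p+1)\cdot2Dh\le4dDh\le8dD\cdot\ell(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
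Claim~\ref{clm:sound} gives the lower bound on the estimate, and it covers the case in which $s$ and $t$ are disconnected. Otherwise, take the basic walks of Lemma~\ref{lem:basic}, whose ends lie in $U$. Cut them before and after each traversal of an exposed edge. Every resulting part is either an edge of $X\setminus F$, which is present in $H$, or a basic walk between vertices of $U$ that avoids $X$. By Claim~\ref{clm:chain},
\[
\dist_H(s,t)\le24dD\cdot\dist_{G-F}(s,t)=O(k^4)\cdot\dist_{G-F}(s,t).
\]
Both the construction and the decoder run in polynomial time. To obtain the stated size for a given $k$, run the construction with parameter $\min\{8k,\lceil\log_2n\rceil\}$. Then $\kappa^8=O(n^{1/k})$, and Lemma~\ref{lem:space} applies.
\end{proof}

\section{Stretch $O(k^2)$ Against an Oblivious Adversary}\label{sec:oblivious}

In this section we prove Theorem~\ref{thm:rand}. As before, we give the construction first, then bound its size, and then show how to answer queries.

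\subsection{Building Route Systems}

Fix a scale $h$ and weights $w$ with $\sum_ew(e)=1$ and $w(e)\ge1/(2m)$ for all $e$. Put $\theta_j=\kappa^{j-d}$ for $0\le j\le d$. Then $\theta_0<w(e)$ for all $e$, and $\theta_d=1$.

The \emph{route system} of $w$ is defined as follows. Let $\mathcal{C}_0$ consist of the singletons $\{v\}$, each rooted at $v$. For $1\le j\le d$, let $\mathcal{C}_j$ be a sparse cover of $G$ with radius $2$ under the \emph{level-$j$ costs} $\ell/h+w/\theta_j$.

For $0\le j<d$ and each intersecting pair $K\in\mathcal{C}_j$, $K'\in\mathcal{C}_{j+1}$, fix a vertex $z\in K\cap K'$. The \emph{connector} $Q$ of this pair follows the tree of $K$ from its root to $z$, and then follows the tree of $K'$ from $z$ to its root. The trees have depth at most $4k$ under their own costs, so
\begin{equation}\label{eq:connector}
\ell(Q)\le8kh\qquad\text{and}\qquad w(Q)\le8k\theta_{j+1}.
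\end{equation}
We say that $Q$ \emph{belongs to} every vertex of $K\cap K'$. Its \emph{guard} $\phi_Q:E\to\mathbb{R}_{\ge0}$ equals $w(e)/\theta_j$ on each edge $e$ with an endpoint in $K\cap K'$, and is zero elsewhere.

\begin{claim}\label{clm:route}
Let $\pi$ be a simple path from $x$ to $y$ with $0<\ell(\pi)\le h$. There is a walk from $x$ to $y$, called the \emph{route} of $\pi$, that consists of at most $2d$ connectors, each traversed in one of its two directions. Each such connector $Q$ belongs to $x$ or to $y$, and satisfies $\phi_Q(\pi)\ge1$.
\end{claim}

\begin{proof}
Let $p\ge1$ be the smallest index with $w(\pi)\le\theta_p$. Put $K_0=\{x\}$. For $1\le j\le p$, let $K_j\in\mathcal{C}_j$ contain the ball of radius $2$ around $x$ under the level-$j$ costs. In particular, $K_p$ contains all of $\pi$. Define $K'_0,\dots,K'_{p-1}$ in the same way from $y$, and put $K'_p=K_p$. The connectors of the pairs $(K_j,K_{j+1})$ lead from $x$ to the root of $K_p$, and those of the pairs $(K'_j,K'_{j+1})$ lead from $y$ to the same root. Together they form the route.

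For $j<p$, consider the shortest prefix of $\pi$ with weight more than $\theta_j$. If $j=0$, this is the first edge, which has the endpoint $x\in K_0\cap K_1$. If $j\ge1$, the prefix without its last edge costs at most $2$ at both levels $j$ and $j+1$, so its vertices lie in $K_j\cap K_{j+1}$. In either case, every edge of the prefix has an endpoint in $K_j\cap K_{j+1}$. The corresponding guard therefore has total value at least $1$ on $\pi$. The argument from $y$ is the same, using for $j=p-1$ that $K'_p$ contains all of $\pi$.
\end{proof}

Define $\load(g)=\sum_{Q\ni g}\|\phi_Q\|_1$, where the sum is over the connectors that contain the edge $g$. Put $\gamma=32dk\kappa\omega^2=\Ot(\kappa^3)$.

\begin{claim}\label{clm:mwu}
One can compute in polynomial time a list of route systems at scale $h$ over which every edge has average load at most $2\gamma$.
\end{claim}

\begin{proof}
A vertex lies in $K\cap K'$ for at most $\omega^2$ pairs from $\mathcal{C}_j\times\mathcal{C}_{j+1}$. The guards of these two levels thus have total norm at most $2\omega^2/\theta_j$. By \eqref{eq:connector},
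\[
\sum_gw(g)\load(g)=\sum_Qw(Q)\|\phi_Q\|_1\le\sum_{j=0}^{d-1}8k\theta_{j+1}\cdot\frac{2\omega^2}{\theta_j}=\frac\gamma2.
\]
Given any probability distribution $\nu$ on $E$, take $w(e)=\nu(e)/2+1/(2m)$. The resulting system has $\sum_g\nu(g)\load(g)\le\gamma$, and $\load(g)\le m\gamma$ for every $g$. We therefore have an oracle of width $m$ for the constraints $\load(g)\le\gamma$. The multiplicative weights method \cite{AHK12} makes $\mathrm{poly}(m)$ calls to such an oracle, and the average of the answers satisfies every constraint within a factor $2$.
\end{proof}

For each edge $g$, let $\psi_g^h$ be the average of $\sum_{Q\ni g}\phi_Q$ over the list. Then $\|\psi^h_g\|_1\le2\gamma$. By Claim~\ref{clm:route}, for a uniformly random system from the list and every simple path $\pi$ with $0<\ell(\pi)\le h$,
\begin{equation}\label{eq:hit}
\Pr[\text{the route of $\pi$ contains $g$}]\le\psi^h_g(\pi).
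\end{equation}

\subsection{Constructing the Labels and Bounding the Space}

Let $c$ be a large constant. At each scale, sample $\lceil c\ln n\rceil$ systems independently from the list. Give names to their clusters, and number the vertices of each tree in depth-first order.

The label of a vertex $v$ contains its name and a description of every connector of a sampled system that belongs to $v$. A description consists of the names of the two clusters, the length of the connector, and the numbers of its vertex $z$ in the two trees. The cluster $\{v\}$ is given the name of $v$.

The label of an edge $g$ has three parts:
\begin{enumerate}
\item The name of $g$.
\item For every tree of a sampled system that contains $g$, the name of its cluster and the interval of numbers in the subtree below $g$.
\item At each scale $h$, the edge $g$ \emph{picks} each $e\in E$ independently with probability $\min\{1,c\ln n\cdot\psi^h_g(e)\}$. For each picked edge, it stores the name, the length and the labels of the two endpoints.
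\end{enumerate}
If $g$ picks more than $4c\gamma\ln n$ edges at some scale, it discards the surplus. The expected number of picks is at most half of this limit. By a Chernoff bound, the probability that any edge discards anything is $n^{-\Omega(c)}$.

\begin{lemma}\label{lem:spacerand}
Every label has $\Ot(\kappa^5)$ bits.
\end{lemma}

\begin{proof}
In each of the $O(\log^2n)$ sampled systems, at most $d\omega^2$ connectors belong to a given vertex, and at most $d\omega$ trees contain a given edge. So a vertex label has $\Ot(\kappa^2)$ bits. An edge label is dominated by the $\Ot(\gamma)=\Ot(\kappa^3)$ vertex labels that it stores.
\end{proof}

\subsection{Reporting Distances}

Given $(s,t,F)$, let $X$ be the set of edges picked by edges of $F$, and let $U=\{s,t\}\cup V(X)$. The decoder has the label of every vertex in $U$. It can also decide whether a connector described in these labels avoids $F$. Indeed, a tree edge lies on the path from the root to $z$ exactly when the number of $z$ is in the interval stored with that edge.

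The decoder builds a graph $H$ on the vertices of $U$ and the clusters named in their labels, identifying $\{v\}$ with $v$. It adds every edge of $X\setminus F$. For every described connector that avoids $F$, it joins the two clusters by an edge of the connector's length. It returns $\dist_H(s,t)$.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
If we map clusters to their roots, every edge of $H$ becomes a walk of the same length in $G-F$. So the estimate is never too small.

Fix a query in which $s$ and $t$ are connected, and fix a shortest path $\pi^*$ between them in $G-F$. For a nontrivial subpath $\pi$ of $\pi^*$, let $h$ be the scale with $h/2<\ell(\pi)\le h$, and put $\sigma(\pi)=\sum_{g\in F}\psi^h_g(\pi)$. There are two cases.
\begin{enumerate}
\item If $\sigma(\pi)\ge1/2$, then no edge of $F$ picks an edge of $\pi$ with probability at most $\exp(-c\ln n\cdot\sigma(\pi))\le n^{-c/2}$.
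\item If $\sigma(\pi)<1/2$, then by \eqref{eq:hit} the route of $\pi$ in a random system avoids $F$ with probability more than $1/2$. The routes in all sampled systems meet $F$ with probability at most $2^{-c\ln n}$.
\end{enumerate}
There are at most $n^2$ subpaths. For large enough $c$, with probability at least $1-n^{-100}$, none of these failure events occurs and no pick is discarded.

Assume this, and cut $\pi^*$ before and after each of its edges in $X$. Those edges are present in $H$. Every other nontrivial part $\pi$ has both ends in $U$ and contains no picked edge. It must then fall under the second case, so one of its sampled routes avoids $F$. By Claim~\ref{clm:route}, all connectors of that route are described in the labels of the ends of $\pi$. The route therefore appears in $H$, and by \eqref{eq:connector} its length is at most $2d\cdot8kh\le64k^2\ell(\pi)$. Summing over the parts gives
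\[
\dist_H(s,t)\le64k^2\cdot\dist_{G-F}(s,t).
\]
Finally, for a given $k$, run the construction with parameter $\min\{5k,\lceil\log_2n\rceil\}$ and apply Lemma~\ref{lem:spacerand}.
\end{proof}

\begin{thebibliography}{ABKCM02}

\bibitem[AAP93]{AAP93}
B.~Awerbuch, Y.~Azar and S.~Plotkin. Throughput-competitive on-line routing. In \emph{FOCS}, 1993.

\bibitem[ABKCM02]{ABKCM02}
Y.~Afek, A.~Bremler-Barr, H.~Kaplan, E.~Cohen and M.~Merritt. Restoration by path concatenation: fast recovery of MPLS paths. \emph{Distributed Computing}, 15(4), 2002.

\bibitem[AHK12]{AHK12}
S.~Arora, E.~Hazan and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 8, 2012.

\bibitem[AP90]{AP90}
B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem[CCFK17]{CCFK17}
S.~Chechik, S.~Cohen, A.~Fiat and H.~Kaplan. $(1+\epsilon)$-approximate $f$-sensitive distance oracles. In \emph{SODA}, 2017.

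\bibitem[CT07]{CT07}
B.~Courcelle and A.~Twigg. Compact forbidden-set routing. In \emph{STACS}, 2007.

\bibitem[DP21]{DP21}
M.~Dory and M.~Parter. Fault-tolerant labeling and compact routing schemes. In \emph{PODC}, 2021.

\bibitem[GHZ21]{GHZ21}
M.~Ghaffari, B.~Haeupler and G.~Zuzic. Hop-constrained oblivious routing. In \emph{STOC}, 2021.

\bibitem[HLRS26]{HLRS26}
B.~Haeupler, Y.~Long, A.~Roeyskoe and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

\bibitem[HRG22]{HRG22}
B.~Haeupler, H.~R\"acke and M.~Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. In \emph{STOC}, 2022.

\bibitem[IEWM23]{IEWM23}
T.~Izumi, Y.~Emek, T.~Wadayama and T.~Masuzawa. Deterministic fault-tolerant connectivity labeling scheme. In \emph{PODC}, 2023.

\bibitem[KKP26]{KKP26}
S.~Khanna, C.~Konrad and A.~Putterman. Fault-tolerant distance oracles below the $n\cdot f$ barrier. arXiv preprint, March 2026.

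\bibitem[Lon26]{Lon26}
Y.~Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.

\bibitem[Lov75]{Lov75}
L.~Lov\'asz. On the ratio of optimal integral and fractional covers. \emph{Discrete Mathematics}, 13(4), 1975.

\bibitem[LPS25]{LPS25}
Y.~Long, S.~Pettie and T.~Saranurak. Connectivity labeling schemes for edge and vertex faults via expander hierarchies. In \emph{SODA}, 2025.

\bibitem[LPS26]{LPS26}
Y.~Long, S.~Pettie and T.~Saranurak. Deterministic edge-fault-tolerant connectivity labeling schemes with nearly optimal label size. arXiv:2609.09031, 2026.

\bibitem[Pel00]{Pel00}
D.~Peleg. Proximity-preserving labeling schemes. \emph{Journal of Graph Theory}, 33(3), 2000.

\bibitem[PPP24]{PPP24}
M.~Parter, A.~Petruschka and S.~Pettie. Connectivity labeling and routing with multiple vertex failures. In \emph{STOC}, 2024.

\bibitem[R\"ac08]{Rac08}
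H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In \emph{STOC}, 2008.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{Journal of the ACM}, 52(1), 2005.

\bibitem[VB81]{VB81}
L.~G.~Valiant and G.~J.~Brebner. Universal schemes for parallel communication. In \emph{STOC}, 1981.

\end{thebibliography}

\end{document}
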